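\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\def\p{\partial}
\def\la{\langle}
\def\ra{\rangle}
\def\Z{\mathbb Z}
\def\R{\mathbb R}

\begin{document}

\begin{center}{\sc Roots of knotted two-spheres and four-manifolds}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{0.5cm}

\section{Introduction}

Let $K$ be a 2-knot, that is, a knotted 2-sphere in $S^4$. Split it into connected summands until no further splitting is possible. Does the outcome depend on the choices made? For classical knots it does not, by Schubert's theorem~\cite{Sch}, and the theory of roots~\cite{Mat,HM} gives uniqueness statements of this kind for graphs and 3-orbifolds. For $n$-knots with $n\geq 3$ it does~\cite{Ke,BHK}. The case $n=2$ has stayed open. In the locally flat category the splitting process stops~\cite{DF}, but Hillman~\cite[\S14.3]{Hi} reports that essentially nothing is known about uniqueness, and raises the question for fibered knots.

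Our main result is that Schubert's theorem holds for fibered 2-knots. {\em Every locally flat fibered 2-knot is a sum of irreducible knots, these are unique up to isotopy and order, and all of them are fibered. In the smooth category the same is true up to invertible knots.} The decompositions being compared are arbitrary. Unique factorization also holds for spun knots and, in the locally flat category, for ribbon knots of one fusion and knots with finite commutator subgroup. It holds for all sums of knots of these types (Theorem~\ref{knots}). What they have in common is that compact parts of a certain covering of the complement embed in $S^1\times S^3$. We call such knots {\em schlicht} and prove that each of them has a unique root (Theorem~\ref{main}). We do not settle the question for arbitrary 2-knots.

Hypersurfaces in a 4-manifold meet along surfaces, so there is no innermost circle argument. Instead of making two splitting hypersurfaces disjoint, we lift one of them to the covering associated with a summand. Then we transplant whatever lies outside that summand into a trivial summand. No surgery theory is involved, so the argument works smoothly and for large fundamental groups.

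For closed 4-manifolds unique factorization fails in general; see~\cite{Bo}. There are uniqueness theorems up to stabilization by $S^2\times S^2$~\cite{KLT} and, for good groups, up to $h$-cobordism~\cite{Kh}. Our method gives uniqueness up to homeomorphism, and up to diffeomorphism modulo invertible homotopy spheres, for sums of nonpositively curved manifolds, mapping tori, and others (Theorem~\ref{mfds}). Lifting a simply connected summand to the universal covering is a familiar device, see for example~\cite[Corollary 20]{Ve}, and the comparison of two splittings by their Bass--Serre trees is standard~\cite{RS}. The new step is the transplantation. We explain it first for manifolds, where it is easiest to see.

\section{Roots of manifolds without knots}

We work in one fixed category, smooth or topological. Manifolds are oriented, equivalences and codimension zero embeddings preserve orientations, submanifolds are locally flat, and hypersurfaces are bicollared. For sums, tubular neighborhoods and isotopies of loops in the topological category see~\cite{FQ,FNOP}. If $H\subset\pi_1W$, then $W_H$ is the associated covering of $W$.

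Closed connected 4-manifolds form a commutative monoid under $\#$, and so do 2-knots. An element $E$ is a {\em unit} if $E\#E'$ is trivial for some $E'$. We write $A\sim B$, and call $A,B$ {\em associates}, if $A=B\#E$ for a unit $E$. Note that associates are summands of each other. A nonunit is {\em irreducible} if it is not a sum of two nonunits. A unit manifold is simply connected with $b_2=0$, and a unit knot has infinite cyclic group. Hence in the topological category all units are trivial (\cite{Fr} and~\cite[11.7A]{FQ}), and $\sim$ is equality. It is not known whether nontrivial smooth units exist.

\begin{definition}
A closed 4-manifold $M$ is {\em schlicht} if every compact subset of the universal covering of $M\setminus\{\mathrm{point}\}$ has a neighborhood that embeds in $S^4$.
\end{definition}

\begin{definition}
A 3-sphere in $M$ is {\em essential} if it does not bound a simply connected submanifold. We call $M$ an {\em atom} if $\pi_1M\neq1$ and $M$ has no essential spheres. A collection of atoms $M_1,\dots,M_n$ is a {\em root} of $M$ if
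$$M\sim M_1\#\cdots\#M_n\#\,r(S^1\times S^3)\quad\mbox{for some } r\geq0.$$
\end{definition}

\begin{theorem}\label{mainm}
A schlicht manifold $M$ has a root, unique up to order and associates, and $r$ depends only on $M$. Consequently $M$ is an associate of a sum of irreducible manifolds, which are unique up to order and associates.
\end{theorem}

The proof is given in Section~\ref{proofm}.

\subsection{Transplantation}

An essential sphere exists exactly when $M$ has a summand $S^1\times S^3$ or is a sum of two non-simply connected manifolds. So an associate of an atom is an atom.

\begin{lemma}\label{herm}
Summands of schlicht manifolds are schlicht. A simply connected schlicht manifold is a unit.
\end{lemma}

\begin{proof}
A punctured summand embeds $\pi_1$-injectively in the punctured manifold, so its universal covering embeds in that of the latter. If $M$ is schlicht and simply connected, then $M$ minus an open ball embeds in $S^4$. Capping off the complement gives an inverse of $M$.
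\end{proof}

Put $W=M\setminus\{\mathrm{point}\}$. A {\em block} is a copy $B\subset W$ of a closed manifold $M_1$ minus an open ball. Its group $H=\pi_1B$ injects into $\pi_1W$, and we regard $B$ as a subset of $W_H$ as well.

\begin{lemma}\label{transm}
Let $M$ be schlicht and $Y\subset W_H$ compact. Then there are a unit $E$ and an embedding $f$ of a connected neighborhood $N$ of $B\cup Y$ in $M_1\#E$ such that $f_*\colon\pi_1N\to\pi_1(M_1\#E)=H$ coincides with the homomorphism induced by $N\subset W_H$.
\end{lemma}

\begin{proof}
Let $O$ be the closure of $W_H\setminus B$. It is connected, and $H=H*\pi_1O$ shows that it is simply connected. So $O$, enlarged by a thin collar of $\p B$ inside $B$, lifts homeomorphically to the universal covering of $W$. Choose a connected relatively compact open subset $P$ of $O$ containing $\p B$ and $Y\cap O$. A neighborhood of $P$ has an embedding $e$ in $S^4$. The connected set $e(P\setminus\p B)$ lies on one side $A$ of the sphere $e(\p B)$, and $A$ is a punctured unit $E$. Glue $A$ to $B$ by $e$, and put $N=B\cup P$ and $f=\mathrm{id}\cup e$. The two homomorphisms agree on $\pi_1B$ and are trivial on $\pi_1P$. By van Kampen's theorem they coincide.
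\end{proof}

We use Bass--Serre theory~\cite{Se} in the following form. A finite system $\mathcal S$ of disjoint $\pi_1$-injective hypersurfaces in $W$ has a dual tree, on which $\pi_1W$ acts.

\begin{enumerate}
\item[(*)] {\em If a finitely generated subgroup $H$ fixes no vertex, then cutting $W_H$ along some component of the preimage of $\mathcal S$ splits $H$ nontrivially.}
\end{enumerate}

Here a nontrivial splitting is an HNN extension, or an amalgam whose factors are both larger than the edge group. To find the component, take an edge on the axis of a hyperbolic element of $H$.

\subsection{Proof of Theorem~\ref{mainm}}\label{proofm}

Split $M$ along essential spheres, setting aside the summands $S^1\times S^3$. By Grushko's theorem the process stops. Simply connected summands are units by Lemma~\ref{herm}, so we get a root.

Suppose $M_1,\dots,M_n$ and $M'_1,\dots,M'_m$ are two roots. The first gives disjoint blocks $B_i\subset W$ with groups $H_i$. Their boundaries and $r$ nonseparating spheres form a system $\mathcal S$. Its dual tree $T$ has trivial edge stabilizers, and the nontrivial vertex stabilizers are the conjugates of the $H_i$. Define $B'_j,H'_j,\mathcal S',T'$ in the same way.

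{\sc Step 1.} We claim that $H_i$ fixes a vertex of $T'$. Otherwise (*) gives a 3-sphere $\Sigma\subset W_{H_i}$ which either does not separate or has two non-simply connected sides. In the first case let $Y$ consist of $\Sigma$ and a loop crossing it once. In the second let $Y$ consist of $\Sigma$ and two noncontractible loops based on $\Sigma$, one on each side. Apply Lemma~\ref{transm}. The images of the loops show that $f(\Sigma)$ is essential in the atom $M_i\#E$, a contradiction.

{\sc Step 2.} By Step 1 and symmetry, $H_i$ lies in a conjugate of some $H'_j$, which lies in a conjugate of some $H_{i'}$. Since $H_i$ fixes only one vertex of $T$, both inclusions are equalities. Thus $n=m$ and, after renumbering, $H_i$ is conjugate to $H'_i$. The quotient of $\pi_1M$ by the normal closure of these groups is free of rank $r$, so $r$ is determined too.

{\sc Step 3.} Lift $B'_i$ to $W_{H_i}$ and apply Lemma~\ref{transm} with $Y=B'_i$. We get an embedding of $B'_i$ in $M_i\#E$ which is an isomorphism on $\pi_1$. Hence $M_i\#E=M'_i\#E'$ with $E'$ simply connected. By Lemma~\ref{herm}, $E'$ is a unit, so $M_i\sim M'_i$.

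Finally, Lemma~\ref{herm} shows that schlicht atoms and $S^1\times S^3$ are irreducible. By the existence of roots, every irreducible summand of $M$ is an associate of one of them. \qed

\section{Roots of 2-knots}

It is convenient to let a {\em knot} be an oriented 2-sphere in a homotopy 4-sphere, up to equivalence of oriented pairs. In the topological category this changes nothing. In the smooth one, a summand of a knot in $S^4$ lies in an invertible homotopy sphere and so has an associate in $S^4$. Moreover, a unit relating two knots in $S^4$ lies in $S^4$. Hence our factorization theorems apply as they stand to knots in the standard $S^4$, where equivalence is the same as isotopy. The unknot is denoted by $U$.

\subsection{Cables, necks, and roots}

A knot $K$ has an exterior $X(K)$, an open complement $W(K)\cong\mathrm{Int}\,X(K)$, a group $G(K)$ normally generated by a meridian $t$, and a homomorphism $\deg\colon G(K)\to\Z$ with $\deg t=1$. The closed manifold $M(K)=X(K)\cup S^1\times D^3$ has the same group. It inherits a spin structure $\sigma$ from the ambient sphere.

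The knot is recovered from $(M(K),t,\sigma)$ by surgery on a loop representing $t$. Indeed, homotopic loops in a 4-manifold are isotopic, and $\sigma$ extends over the surgery for exactly one of the two framings. In this way knots correspond bijectively to triples $(M,t,\sigma)$, where $M$ is closed, $H_1(M)=\Z$, $\chi(M)=0$, and $t$ is a conjugacy class normally generating $\pi_1M$. Both spin structures on $S^1\times S^3$ give $U$.

Let $Q$ be a knot with meridian $s$, and let $k\geq1$. Remove from $M(K)$ a tubular neighborhood of a loop representing $t^k$. Glue in $X(Q)$ so that orientations and spin structures match and $s$ goes to $t^k$. By~\cite{Gl} the gluing map is unique up to isotopy. We get a knot $K[k,Q]$ with meridian $t$ and group $G(K)*_{t^k=s}G(Q)$. This is a case of the satellite construction of~\cite{Ka}. We have $K[1,Q]=K\#Q$, and we call $C_kQ=U[k,Q]$ the {\em $k$-cable} of $Q$. A loop representing $t^k$ can be moved into a neighborhood of a loop representing $t$, and therefore
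$$K[k,Q]=K\#C_kQ,\qquad C_k(Q\#R)=C_kQ\#C_kR,\qquad C_kC_lQ=C_{kl}Q.$$
Since $C_kU=U$, cables of units are units.

\begin{definition}
A {\em neck} of degree $k\geq1$ is a hypersurface $\Sigma\cong S^1\times S^2$ in $M(K)$ whose circle factor represents a conjugate of $t^k$.
\end{definition}

\begin{lemma}\label{neck}
For any neck $\Sigma$ of degree $k$ there are knots $K_0,Q$ such that $K=K_0[k,Q]$ and $\Sigma$ bounds the inserted copy of $X(Q)$. If $k=1$, either side of $\Sigma$ may be taken as $X(Q)$.
\end{lemma}

\begin{proof}
Let $s$ be the circle factor. It has infinite order, so $\Sigma$ splits $G=G(K)$ over $\la s\ra$. Since $t^k$ fixes a vertex of the dual tree, so does $t$. If $\Sigma$ did not separate, intersection with it would give an epimorphism $G\to\Z$ killing $t$, which is impossible. Hence $G=A*_{\la s\ra}H$, and we may assume $t\in A$. If $k=1$, either factor can serve as $A$.

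Killing $A$ shows that $s$ normally generates $H$. As $\deg s\neq0$, the abelianization of $H$ is $\la s\ra$, so there is a retraction $G\to A$. It shows that $t$ normally generates $A$ and that $s$ is conjugate to $t^k$ in $A$. Cut along $\Sigma$ and fill in both sides with $S^1\times D^3$, extending the spin structures. The two closed manifolds have $H_1=\Z$ and hence $\chi=b_2\geq0$. Their Euler characteristics add up to zero, so both vanish. These manifolds define $K_0$ and $Q$.
\end{proof}

\begin{definition}
A neck is {\em essential} if it splits $G(K)$ nontrivially. In the notation of Lemma~\ref{neck}, this means that $G(Q)$ is noncyclic and that $k\geq2$ or $G(K_0)$ is noncyclic. A knot with noncyclic group and no essential necks is an {\em atom}.
\end{definition}

If $K\#E=K_0\#C_kQ$ and $E\#E'=U$, then $K=(K_0\#E')\#C_kQ$. So associates of atoms are atoms.

\begin{definition}
A {\em root} of $K$ is a collection of pairs $(k_1,Q_1),\dots,(k_n,Q_n)$, $n\geq0$, such that all $Q_i$ are atoms and $K\sim C_{k_1}Q_1\#\cdots\#C_{k_n}Q_n$.
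\end{definition}

\begin{definition}
A knot $K$ is {\em schlicht} if every compact subset of $W(K)_{\la t\ra}$ has a neighborhood with an embedding in $S^1\times S^3$ that takes each loop homotopic to $t^m$ to a loop of degree $m$.
\end{definition}

\begin{theorem}\label{main}
A schlicht knot has a root. It is unique up to order and replacing the atoms by associates.
\end{theorem}

Existence is proved in Section~\ref{exist} and uniqueness in Section~\ref{uniq}.

\subsection{Behavior of blocks with respect to coverings}

Write $W=W(K)$ and $G=G(K)$. A {\em block} of degree $k$ is a copy $B\subset W$ of an exterior $X(Q)$, embedded so that spin structures match and the meridian $s$ of $Q$ represents a conjugate of $t^k$. Its boundary is a neck, and its group $H=G(Q)$ injects into $G$. We again regard $B$ as a subset of $W_H$.

\begin{lemma}\label{her}
Let $K$ be schlicht.
\begin{enumerate}
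\item Compact subsets of $W_{\la t^k\ra}$ have neighborhoods that embed in $S^1\times S^3$ so that loops homotopic to $t^{km}$ get degree $m$. Compact subsets of the universal covering have neighborhoods that embed in $S^4$.
\item If $X(Q)$ is a block, then $Q$ is schlicht. In particular, summands and associates of $K$ are schlicht.
\item If $G$ is cyclic, then $K$ is a unit.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Project the compact set to $W_{\la t\ra}$ and embed a neighborhood of the image in $S^1\times S^3$. By the condition on degrees, this embedding lifts to an embedding of the $k$-fold cyclic coverings. It also lifts to the infinite cyclic ones, and $\R\times S^3\subset S^4$.

(2) Since $H$ injects into $G$, the covering $W(Q)_{\la s\ra}$ is an open subset of $W_{\la s\ra}$. Apply (1).

(3) Now $W_{\la t\ra}=W$, so $X(K)$ embeds in $S^1\times S^3$ and its boundary is a neck of degree one. Choose the spin structure of $S^1\times S^3$ to match that of $X(K)$. By Lemma~\ref{neck}, $K$ is a summand of $U$.
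\end{proof}

\begin{lemma}\label{conj}
If $c\in H$ is conjugate in $G$ to $t^m$, $m\geq1$, then $k$ divides $m$ and $c$ is conjugate in $H$ to $s^{m/k}$.
\end{lemma}

\begin{proof}
The neck $\p B$ gives $G=A*_{\la s\ra}H$. The end of $W$ lies outside $B$, so $t$ is conjugate into $A$. In the dual tree, $c$ fixes the vertex of $H$ and some vertex of type $A$. Hence it fixes an edge at the former, so it is conjugate in $H$ to a power of $s$. The exponent is found by taking degrees.
\end{proof}

\begin{lemma}\label{trans}
Let $K$ be schlicht, $B=X(Q)$ a block, and $Y\subset W_H$ compact. Then there are a unit $E$ and an embedding $f$ of a connected neighborhood $N$ of $B\cup Y$ in $M(Q\#E)$ with the following properties.
\begin{enumerate}
\item On $B$ it is the standard inclusion $X(Q)\subset M(Q\#E)$.
\item The map $f_*\colon\pi_1N\to G(Q\#E)=H$ coincides with the homomorphism induced by $N\subset W_H$.
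\end{enumerate}
\end{lemma}

\begin{proof}
Let $O$ be the closure of $W_H\setminus B$. It is connected, and $H=H*_{\la s\ra}\pi_1O$ gives $\pi_1O=\la s\ra$. So $O$, enlarged by a thin collar of $\p B$ inside $B$, lifts homeomorphically to $W_{\la s\ra}$. Choose a connected relatively compact open subset $P$ of $O$ containing $\p B$ and $Y\cap O$. By Lemma~\ref{her}(1), a neighborhood of $P$ has an embedding $e$ in $S^1\times S^3$ that takes loops homotopic to $s^m$ to loops of degree $m$. Give $S^1\times S^3$ the spin structure that matches the one on $\p B$.

Then $e(\p B)$ is a neck of degree one in $M(U)$, and the connected set $e(P\setminus\p B)$ lies on one side of it. By Lemma~\ref{neck}, this side is the exterior of a summand $E$ of $U$, that is, of a unit. Gluing it to $B$ by $e$ gives $M(Q\#E)$. Put $N=B\cup P$ and $f=\mathrm{id}\cup e$. The two homomorphisms agree on $\pi_1B$. They agree on $\pi_1P$ by the condition on degrees, since $G(E)=\la s\ra$. By van Kampen's theorem they coincide.
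\end{proof}

\section{Existence of a root}\label{exist}

Suppose that $K\sim C_{k_1}Q_1\#\cdots\#C_{k_n}Q_n$. Then $W(K)$ is obtained from the complement of a unit by inserting disjoint blocks $X(Q_i)$. So $G(K)$ is the fundamental group of a {\em star} of groups: the center carries $\la t\ra$, the leaves carry $G(Q_i)$, and the edges carry $\la t^{k_i}\ra$. The first lemma is a version of the finiteness theorem of~\cite{DF}.

\begin{lemma}\label{bound1}
If all $G(Q_i)$ are noncyclic, then $n$ is bounded by a constant depending only on $K$.
\end{lemma}

\begin{proof}
For $n\geq3$ the star is a minimal graph of groups with cyclic edge groups and no vertices of valence two. By~\cite{BF}, the number of vertices of such a decomposition of a finitely presented group is bounded in terms of the group.
\end{proof}

We must also exclude endless cabling. This is an instance of the finiteness of unfoldings (compare~\cite{RS}), and we prove it with Dunwoody's version of Kneser's argument.

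\begin{lemma}\label{bound2}
There is no infinite sequence of knots $Q_0,Q_1,\dots$ with noncyclic groups such that $Q_{j-1}\sim C_{d_j}Q_j$ and $d_j\geq2$ for all $j\geq1$.
\end{lemma}

\begin{proof}
Suppose there is one. Let $s$ be the meridian in $H=G(Q_0)$, and put $m_j=d_1\cdots d_j$. For each $N\geq1$, the group $H$ is the fundamental group of a segment of groups with vertex groups
$$\la s\ra,\ \la s^{m_1}\ra,\ \dots,\ \la s^{m_{N-1}}\ra,\ G(Q_N)$$
and edge groups $\la s^{m_1}\ra,\dots,\la s^{m_N}\ra$. Let $T_N$ be its tree. Collapsing the last edge gives $T_{N-1}$. Collapsing all the others gives the nontrivial splitting $H=\la s\ra*_{\la s^{m_N}\ra}G(Q_N)$.

{\sc Step 1.} Take a finite simplicial 2-complex $Z$ with $\pi_1Z=H$ in which $s$ is represented by an embedded edge loop $\lambda$. Choose equivariant maps from the vertices of the universal covering $\widetilde Z$ to the vertices of $T_N$, one after another and compatibly with the collapses $T_N\to T_{N-1}$. We require that the vertices of the $s$-invariant lift of $\lambda$ go to the vertex with stabilizer $\la s\ra$. Extend these maps by sending edges to geodesics and triangles to tripods. The preimages of the midpoints of edges project to finite systems $\mathcal P_N$ of disjoint two-sided tracks in $Z$~\cite{Du}. These miss $\lambda$, and by compatibility we can arrange that $\mathcal P_{N-1}\subset\mathcal P_N$.

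{\sc Step 2.} The tracks of $\mathcal P_N\setminus\mathcal P_{N-1}$ correspond to the last edge. So the image in $H$ of the fundamental group of each of them is conjugate into $\la s^{m_N}\ra$. The vertices of the tree dual to these tracks map equivariantly to the tree of $\la s\ra*_{\la s^{m_N}\ra}G(Q_N)$, on which $H$ has no fixed point. Hence one of these tracks, say $\tau_N$, splits $H$ nontrivially.

{\sc Step 3.} The number of disjoint pairwise nonparallel tracks in $Z$ is bounded~\cite{Du}, so infinitely many $\tau_N$ are parallel. Their common group is conjugate into $\la s^{m_N}\ra$ for infinitely many $N$. Taking degrees, we see that it is trivial. Thus $H$ splits nontrivially over the trivial group, and $s$ lies in a vertex group because the track misses $\lambda$. This is impossible, since $s$ normally generates $H$.
\end{proof}

\begin{corollary}\label{exists}
Every schlicht knot $K$ has a root.
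\end{corollary}

\begin{proof}
If $G(K)$ is cyclic, then $K$ is a unit and the root is empty. Otherwise start with the pair $(1,K)$. All knots that appear below are schlicht by Lemma~\ref{her}(2).

Suppose $(k,Q)$ is in the current collection and $Q$ is not an atom. An essential neck gives $Q=Q'\#C_dQ''$ with $G(Q'')$ noncyclic. If $G(Q')$ is noncyclic too, replace $(k,Q)$ by $(k,Q')$ and $(kd,Q'')$. If it is cyclic, then $d\geq2$ and $Q'$ is a unit, and we replace $(k,Q)$ by $(kd,Q'')$ alone. In both cases the sum of the cables remains an associate of $K$. By Lemma~\ref{bound1} there are only finitely many moves of the first kind. After the last of them, Lemma~\ref{bound2} allows only finitely many moves of the second kind.
\end{proof}

\section{Uniqueness of the root}\label{uniq}

In this section $K$ is schlicht and $W=W(K)$.

\begin{lemma}\label{elliptic}
Let $B=X(Q)$ be a block with group $H$ such that $Q$ is an atom. Let $\mathcal S\subset W$ be a finite system of disjoint necks, which may intersect $B$ in any way. Then $H$ fixes a vertex of the tree dual to $\mathcal S$.
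\end{lemma}

\begin{proof}
Suppose not. By (*), some component $\Sigma$ of the preimage of $\mathcal S$ in $W_H$ splits $H$ nontrivially. A power of $t$ fixes an edge of the tree. So $t$ fixes a vertex, and so does the meridian $s$ of $Q$. Since $s$ normally generates $H$, the splitting is not an HNN extension. Thus $\Sigma$ separates $W_H$, and $H=H^+*_CH^-$, where $C=\pi_1\Sigma$ and $H^\pm\neq C$.

{\em Case 1.} Suppose $C=1$. Then $s$ is conjugate into one of the free factors and cannot normally generate $H$, a contradiction.

{\em Case 2.} Suppose $C\neq1$. Then $\Sigma$ is a finite covering of a neck, so $\Sigma\cong S^1\times S^2$. A generator $c$ of $C$ is conjugate in $G$ to a positive power of $t$. By Lemma~\ref{conj}, it is conjugate in $H$ to a positive power of $s$.

Choose loops $\gamma^\pm$ based at a point of $\Sigma$, lying otherwise on the two sides of $\Sigma$ and representing elements of $H^\pm\setminus C$. Apply Lemma~\ref{trans} to $Y=\Sigma\cup\gamma^+\cup\gamma^-$. By property (2), $f(\Sigma)$ is a neck in $M(Q\#E)$ with group $C$. The loops $f(\gamma^\pm)$ lie on its two sides and, again by (2), represent elements outside $C$. So $f(\Sigma)$ is essential. But $Q\#E$ is an atom.
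\end{proof}

The next lemma says that, inside a schlicht knot, a block is determined by its subgroup.

\begin{lemma}\label{rigid}
Let $B=X(Q)$ and $B'=X(Q')$ be blocks whose groups $H,H'$ are conjugate in $G$. Then they have the same degree, and $Q\sim Q'$.
\end{lemma}

\begin{proof}
The degree of a block generates the image of its group under $\deg$, so the degrees agree. Lift $B'$ to $W_H$ so that $\pi_1B'\to H$ is an isomorphism. By Lemma~\ref{conj}, the meridians $s'$ and $s$ are freely homotopic in $W_H$. Let $Y$ be the union of $B'$ and the image of such a homotopy, and apply Lemma~\ref{trans}.

There are two spin structures on $N$: one comes from $W_H$ and the other is pulled back by $f$. They agree on $B$, so their difference in $H^1(N;\Z/2)$ vanishes on $s$. Hence it vanishes on $s'$, which generates $H_1(B')$, and the two structures agree on $B'$.

Thus $f(B')$ is a copy of $X(Q')$ in $M(Q\#E)$ with the correct orientation, meridian, and spin structure, and it is bounded by a neck of degree one. By Lemma~\ref{neck}, $Q\#E=Q'\#R$ for some knot $R$. Since $f(B')$ carries the whole group, $G(R)$ is cyclic. By Lemma~\ref{her}, $R$ is schlicht and therefore a unit.
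\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Existence is Corollary~\ref{exists}. Two roots give two families of disjoint blocks in $W$, with groups $H_i$ and $H'_j$. The trees $T,T'$ dual to their boundaries are the trees of the two stars. All edge stabilizers are cyclic, and the noncyclic vertex stabilizers are the conjugates of the $H_i$ and of the $H'_j$, respectively.

By Lemma~\ref{elliptic}, $H_i$ lies in a conjugate of some $H'_j$, which in turn lies in a conjugate of some $H_{i'}$. A noncyclic group fixes at most one vertex of $T$, so both inclusions are equalities. For the same reason different $H_i$ are not conjugate, and neither are different $H'_j$. We get a bijection between the two families under which corresponding groups are conjugate. Apply Lemma~\ref{rigid}.
\end{proof}

\begin{corollary}\label{ufd}
A schlicht knot which is not a unit is a sum of irreducible knots. In any two such decompositions the summands are the same up to order and associates.
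\end{corollary}

\begin{proof}
All summands are schlicht and so have roots. The union of roots of the summands is a root of the sum, and only units have empty roots. By Theorem~\ref{main}, a schlicht knot is irreducible exactly when its root consists of a single pair. So the irreducible summands of any decomposition are associates of the knots $C_{k_i}Q_i$ given by the root.
\end{proof}

\section{Fibered, spun, and ribbon knots}

\subsection{Examples of schlicht knots}

\begin{lemma}\label{sums}
A sum of two schlicht knots is schlicht. The same is true for closed manifolds.
\end{lemma}

\begin{proof}
An exterior embeds in its own interior, so we may use exteriors, with outer collars, in place of open complements. The exterior of $K_1\#K_2$ is the union of $X(K_1)$ and $X(K_2)$ along a solid torus $D$ with meridional core. Its covering associated with $\la t\ra$ is a tree of coverings of the $X(K_i)$, called {\em chambers}, glued along coverings of $D$, called {\em walls}.

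Fix a base chamber carrying $\la t\ra$. For any other chamber $V$, the wall facing the base carries $\pi_1V$. So either $V$ is a universal covering and this wall is $\R\times D^2$, or $V$ is associated with some $\la t^k\ra$ and the wall is a solid torus.

Let $Y$ be a compact set. Enlarge it so that it is connected, meets the base chamber, and meets each wall in the empty set, a ball $I\times D^2$, or a whole solid torus. We embed $Y$ one chamber at a time, starting from the base. When a chamber $V$ is added, the part $D'$ of $Y$ in its wall lies in the boundary of what is already embedded. Let $D'\times[0,1]$ be a thin outer collar there.

By Lemma~\ref{her}(1), the set $Y\cap V$, together with an outer collar of $D'$ on the opposite side, embeds in $S^4$ or in $S^1\times S^3$. This second collar is a standard ball in the first case, and a tubular neighborhood of a loop of degree one in the second. So its closed complement is another copy of $D'\times[0,1]$, with $D'$ as $D'\times\{0\}$. Identify this complement with the first collar. This extends the embedding over $Y\cap V$. Degrees of loops are correct in each chamber, and hence everywhere, because the sets $D'$ are connected.

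For manifolds, $(M_1\#M_2)$ minus a ball is a boundary sum. The same proof applies, with all walls being balls.
\end{proof}

By a {\em punctured sphere} we mean $S^3$ minus finitely many open balls with disjoint closures. Let $F$ be a closed 3-manifold, possibly with a point removed. Then
\begin{enumerate}
\item[(**)] {\em every compact subset of the universal covering $\widetilde F$ lies in the interior of a punctured sphere.}
\end{enumerate}
Indeed, by geometrization a prime 3-manifold is covered by $S^3$, $\R^3$, or $S^2\times\R$ (see~\cite{AFW}). These have property (**). It is preserved when we remove locally finite families of balls or points and glue along boundary spheres in the pattern of a tree.

\begin{lemma}\label{fibered}
Fibered knots are schlicht.
\end{lemma}

\begin{proof}
The fiber is a 3-manifold, so we may assume that the monodromy is smooth. Let $F$ be the open fiber. Then
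$$W_{\la t\ra}=\widetilde F\times[0,1]\,/\,(x,1)\sim(\varphi(x),0)$$
for a lift $\varphi$ of the monodromy. A given compact set lies in the image of $C\times[0,1]$ with $C$ compact. Choose punctured spheres $D,D'\subset\widetilde F$ such that
$$C\cup\varphi^{-1}(C)\subset\mathrm{Int}\,D,\qquad D\cup\varphi(D)\subset\mathrm{Int}\,D'.$$
Take an orientation preserving embedding $e\colon D'\to S^3$. The complements of $e(D)$ and $e\varphi(D)$ consist of balls, by Alexander's theorem. So there is an orientation preserving diffeomorphism $h$ of $S^3$ with $he=e\varphi$ on $D$. It is isotopic to the identity~\cite{Ce}, so its mapping torus is $S^1\times S^3$.

The image of $(\mathrm{Int}\,D'\times(0,1))\cup(\mathrm{Int}\,D\times\{1\})$ in $W_{\la t\ra}$ is open and contains the given compact set. The map $e\times\mathrm{id}$ embeds it in the mapping torus of $h$ and commutes with the projections to the circle.
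\end{proof}

This covers, in particular, all $k$-twist spun knots with $k\neq0$~\cite{Ze}.

\begin{lemma}\label{others}
The Artin spin of any classical knot is schlicht. In the topological category, so are all knots with finite commutator subgroup and all ribbon knots of one fusion.
\end{lemma}

\begin{proof}
In each case we work with $M(K)_{\la t\ra}$, which contains $W_{\la t\ra}$ as an open subset. In Cases 2 and 3 we use the fact that a closed oriented 4-manifold with $\pi_1=\Z$ and $\chi=0$ is homeomorphic to $S^1\times S^3$~\cite[10.7A]{FQ}.

{\em Case 1.} Let $K$ be the spin of a classical knot with exterior $J$. Then $M(K)=\p(J\times D^2)$ and $M(K)_{\la t\ra}=\p(J_{\la t\ra}\times D^2)$. By~\cite{Si}, the covering of $J$ associated with a peripheral subgroup is a compact manifold $V$ with a closed subset of $\p V$ removed. In our case $V$ is aspherical with group $\Z$, so it is a solid torus. Thus $M(K)_{\la t\ra}$ is an open subset of $\p(V\times D^2)=S^1\times S^3$.

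{\em Case 2.} If the commutator subgroup is finite, then $M(K)_{\la t\ra}$ is closed with $\pi_1=\Z$ and $\chi=0$.

{\em Case 3.} Let $K$ be ribbon of one fusion. The exterior of its ribbon disc is a 5-dimensional handlebody $V$ with one 0-handle, two 1-handles, and one 2-handle, and $\p V=M(K)$. We may assume that the 2-handle is attached along a cyclically reduced word. This word is not a proper power, since $H_1(V)=\Z$. Therefore the corresponding 2-complex $Z$ has the following property~\cite{HW,LW}: a finite connected complex immersed in $Z$ is simply connected or has $\chi\leq0$.

Given a compact set in $\p V_{\la t\ra}$, choose a finite connected subcomplex $Z_0\subset Z_{\la t\ra}$ whose handles contain a neighborhood of it and for which $\pi_1Z_0\to\la t\ra$ is onto. The kernel of this map is normally generated by finitely many loops. Attach van Kampen diagrams along them and fold. We get a finite complex $Z_1\supset Z_0$ with $\pi_1Z_1=\la t\ra$ and an immersion $Z_1\to Z_{\la t\ra}$ extending the inclusion of $Z_0$. Hence $\chi(Z_1)\leq0$.

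Pull back the handles along this immersion. This gives a compact handlebody $V_1\simeq Z_1$ and a locally injective map $V_1\to V_{\la t\ra}$ which is the inclusion on the handles of $Z_0$. So a neighborhood of the given compact set embeds in $\p V_1$, with the correct degrees. Finally, $\pi_1\p V_1=\Z$ and $0\leq b_2(\p V_1)=\chi(\p V_1)=2\chi(Z_1)\leq0$. Thus $\p V_1$ is homeomorphic to $S^1\times S^3$.
\end{proof}

\subsection{Factorization theorems}

\begin{lemma}\label{fibsum}
Every summand of a fibered knot is an associate of a fibered knot.
\end{lemma}

\begin{proof}
Let $K=K_1\#K_2$ be fibered and put $G_i=G(K_i)$. If one of the $G_i$ is cyclic, then that summand is a unit by Lemmas~\ref{fibered} and~\ref{her}, and we are done. So assume that neither is.

The manifold $M(K)$ is the mapping torus of a diffeomorphism $\varphi$ of a closed 3-manifold $F$. The group $\Gamma=\pi_1F$ is the kernel of $\deg$. Hence $\Gamma=\Gamma_1*\Gamma_2$, where the factors $\Gamma_i=\Gamma\cap G_i$ are nontrivial and normalized by $t$. Stallings' proof of Kneser's conjecture~\cite[Chapter 7]{He} gives a 2-sphere $S\subset F$ inducing this splitting.

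Under $\pi_2F\cong H^1_c(\widetilde F)\cong H^1(\Gamma;\Z\Gamma)$, the class of $S$ corresponds, up to sign, to the set of elements whose normal form begins in $\Gamma_1$. This set is invariant under conjugation by $t$. So $\varphi(S)$ is homotopic to $S$, and hence isotopic to it~\cite{La}. After an isotopy we may assume $\varphi(S)=S$. The sides of $S$ are not interchanged, because $t$ normalizes $\Gamma_1$, which is not conjugate to $\Gamma_2$ in $\Gamma$. So we may assume that $\varphi$ is the identity near $S$.

The circle factor $s$ of $S\times S^1\subset M(K)$ has degree one and normalizes $\Gamma_1$ and $\Gamma_2$. Then $t^{-1}s\in\Gamma$ normalizes both free factors, so $s=t$. Thus $S\times S^1$ is a neck of degree one. Its sides are the exteriors of fibered knots $K'_1,K'_2$, with groups $G_1,G_2$. Removing a meridional loop from either side makes the other side a block in $W(K)$. By Lemma~\ref{rigid}, $K_i\sim K'_i$.
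\end{proof}

Combining Corollary~\ref{ufd} with Lemmas~\ref{sums}--\ref{fibsum}, we obtain the result announced in the introduction.

\begin{theorem}\label{knots}
Let $K\subset S^4$ be a 2-knot.
\begin{enumerate}
\item Suppose $K$ is locally flat and is a sum of fibered knots, spun knots, ribbon knots of one fusion, and knots with finite commutator subgroup. Then $K$ is a sum of irreducible knots, and these are unique up to isotopy and order. If $K$ is fibered, so is every summand of $K$.
\item Suppose $K$ is smooth and is a sum of smoothly fibered knots and spun knots. Then $K$ is an associate of a sum of irreducible smooth knots, and these are unique up to order and associates. If $K$ is fibered, every summand of $K$ is an associate of a fibered knot.
\end{enumerate}
In both cases, if $K=A\#L=B\#L$ for arbitrary knots $A,B,L$, then $A\sim B$.
\end{theorem}

\begin{theorem}\label{mfds}
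Let $M$ be a sum of closed oriented 4-manifolds, each of which is a mapping torus or has universal covering equivalent to an open subset of $S^4$. Then $M$ is an associate of a sum of irreducible manifolds. In the topological category these are unique up to order and homeomorphism. In the smooth category they are unique up to order, diffeomorphism, and adding invertible homotopy spheres.
\end{theorem}

\begin{proof}
A mapping torus is covered by $\widetilde F\times\R$. By (**), compact subsets of this covering have neighborhoods that embed in $S^3\times\R\subset S^4$. So $M$ is schlicht by Lemma~\ref{sums}, and Theorem~\ref{mainm} applies.
\end{proof}

The second condition in Theorem~\ref{mfds} holds for all nonpositively curved manifolds, by the Cartan--Hadamard theorem. In the topological category it holds for all aspherical manifolds whose universal covering is simply connected at infinity~\cite{Fr}.

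\begin{remark}
The hypothesis of Theorem~\ref{main} is a real restriction on the method. By Lemma~\ref{her}(1), it forces the intersection form of the universal covering of the complement to vanish, and we do not know whether this condition is sufficient in the topological category. In the smooth category, a knot with cyclic group is schlicht only if it is a unit. Niu~\cite{Ni} shows that the units in $S^4$ are exactly the knots with complement diffeomorphic to $S^1\times\R^3$. A knot with cyclic group and a different complement has been announced in~\cite{OA}. We have not used these results. By Lemma~\ref{her}, such a knot is not a summand of any fibered or spun knot.
\end{remark}

\end{document}
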